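\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{open}{Open Question}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\pr}{\mathrm{price}}
\newcommand{\nx}{\mathrm{next}}
\newcommand{\vmax}{v_{\max}}

\begin{document}

\title{One Coin Flip Suffices for Truthful XOS Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how much randomness truthful combinatorial auctions need. For $n$ bidders with XOS (in particular, submodular) valuations over $m$ items, randomized truthful mechanisms approximate the optimal welfare within $O(\log\log m)$. The best published deterministic ratio is about $\sqrt m$, even if quasi-polynomial communication is allowed.

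Our main result is a deterministic truthful mechanism whose welfare is at least $\OPT/\alpha-\max_i v_i(M)$, where $\alpha=(\log\log(m+n))^{O(1)}$. It is an $\alpha$-approximation whenever no single bidder is worth more than $\OPT/\alpha$. A single fair coin turns it into a universally truthful $2\alpha$-approximation for all instances. The communication is polynomial in $m$ and quasi-polynomial in $n$, and every menu is a vector of item prices.

The proof has three steps. We solve a hat guessing game in which $\poly(\log\log N)$ players find a good seed among $N$ seeds. We then construct a price-learning mechanism whose seed has polylogarithmic length. Finally, we split the market into submarkets that their own members cannot manipulate, and let the submarkets play the game.
\end{abstract}

\section{Introduction}

Algorithmic Mechanism Design asks how much of the power of approximation algorithms survives when the input is held by selfish bidders. In combinatorial auctions, the known answer depends greatly on whether the auctioneer may toss coins. A randomized mechanism can learn prices from a random sample of the bidders and offer them to the others. A deterministic mechanism that sets aside a fixed sample may learn nothing from it.

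Dobzinski \cite{D16b} proposed to understand the limits of truthful mechanisms through the \emph{menus} that they present to the bidders. In rich domains, a mechanism with low communication has few menus, and a mechanism that makes few demand queries has menus composed of few price vectors. He asked whether a deterministic mechanism with such simple menus can approximate the welfare within $m^{1/2-\epsilon}$.

This paper shows that, as long as no bidder dominates the market, a single price vector per bidder is enough for a ratio polynomial in $\log\log(m+n)$. The random bits can be replaced by carefully chosen functions of the other bidders' valuations.

\subsection*{The Setting}

There are $n$ bidders and a set $M$ of $m$ items. Bidder $i$ has a private XOS valuation $v_i$. We write $\OPT$ for the optimal welfare and $\vmax=\max_i v_i(M)$. As in \cite{D16b}, a mechanism is \emph{truthful} if following it is an ex-post Nash equilibrium, and its cost is the number of bits exchanged. It is \emph{universally truthful} if it is a distribution over deterministic truthful mechanisms.

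In an \emph{item-pricing mechanism}, each bidder faces prices in $[0,\infty]^M$ that depend only on the other valuations, and buys a profit-maximizing bundle. The prices must guarantee that these bundles are disjoint. Such mechanisms are truthful. Formal details appear in Appendix~\ref{app-formal}.

\subsection*{Randomization in Truthful Combinatorial Auctions}

If incentives are ignored, XOS valuations admit an $\frac e{e-1}$-approximation \cite{DS06}. For universally truthful mechanisms, a long line of work (e.g., \cite{DNS06,KV12,D16a}) led to the ratio $O((\log\log m)^3)$ of Assadi and Singla \cite{AS19}. This was improved to $O((\log\log m)^2)$ by Assadi, Kesselheim and Singla \cite{AKS21}, and recently to $O(\log\log m)$ by Rubinstein and Singla \cite{RS26}. These last three mechanisms partition the bidders uniformly at random, and so use $\Omega(n)$ random bits.

For deterministic mechanisms, the ratio $O(\sqrt m)$ of \cite{DNS05} was improved to $O(\sqrt{m/\log m})$ by Qiu and Weinberg \cite{QW24}. They also show that VCG-based mechanisms cannot do much better, even with quasi-polynomial communication. Qiu \cite{Q26} proves a polynomial lower bound on the ratio of deterministic \emph{dominant-strategy} mechanisms. For truthful mechanisms in general, the framework of \cite{D16b} has produced constant-factor separations from algorithms \cite{AKSW20,RTWZ24}.

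\subsection*{A Deterministic Mechanism}

\noindent\textbf{Theorem:} For XOS bidders there is a deterministic item-pricing mechanism with communication complexity $\poly(m)\cdot 2^{\poly(\log n)}$ that obtains welfare at least $\OPT/\alpha$ whenever $\vmax\le \OPT/\alpha$. Here $\alpha=(\log\log(m+n))^{O(1)}$.

\medskip
In particular, the welfare is always at least $\OPT/\alpha-\vmax$. A second-price auction for the grand bundle has welfare $\vmax$. Choosing between the two mechanisms with equal probability gives:

\medskip\noindent\textbf{Corollary:} With the same communication, there is a universally truthful $2\alpha$-approximation mechanism for XOS bidders that uses one random bit.

\subsection*{Guessing a Good Seed}

Suppose that the market has been divided into disjoint submarkets. Each submarket has a set of bad seeds, on which a randomized mechanism performs poorly. It may not choose its own seed, since its members would manipulate the choice. Its seed may, however, depend on the bad sets of the other submarkets. We want at least one submarket to receive a good seed.

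The link between hat guessing and derandomization of auctions is due to Aggarwal et al.\ \cite{AFGHIS05}, who studied revenue from digital goods. Our game resembles Levine's hat puzzle \cite{B14,AFKK22}, except that the hats are chosen adversarially and one success is enough. We pay for every additional submarket, so the number of players is crucial.

\medskip\noindent\textbf{Theorem:} If there are $N$ seeds and a $\rho$ fraction of them is good for each player, then $O((\log\log N)^4/\rho)$ players can guarantee that one of them picks a good seed.

\subsection*{Learning Prices with a Short Seed}

Finding a bad set requires trying every seed, so the seed must be short. The analyses of \cite{AS19,AKS21} rely on the freedom to change the group of one bidder without changing the group of any other. A small sample space does not have this property. Kesselheim, Kleinberg and Niazadeh \cite{KKN15} study low-entropy orders for secretary problems, and find that they suffice for some algorithms but not for others.

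We construct a small sample space in which any bidder can be moved far while all other bidders move only slightly. The use of nearly orthogonal vectors for this purpose is borrowed from the Ruzsa--Szemer\'edi graphs of Fischer et al.\ \cite{F02}. The binary search over prices and the accounting by revenue and profit follow \cite{AS19,AKS21}. The learning rule is new, and its analysis rests on a maximal inequality.

\medskip\noindent\textbf{Theorem:} Given a number $\tau$ with $\vmax\le\tau\le\OPT$, there is a universally truthful $O((\log\log(m+n))^3)$-approximation that uses $\poly(\log n,\log\log m)$ random bits.

\subsection*{Splitting the Market}

It remains to create the submarkets. No fixed partition works, since all the value might lie in one part. We cut the sequence of bidders into a few valuable blocks, in such a way that a block's members have no influence on its endpoints. Every two blocks then divide the items by a rule that depends on neither of them. A second hat game guarantees that, for at least one block, all of these divisions behave like random ones.

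\subsection*{Implications and Limitations}

\paragraph{Simple menus.} In the terminology of \cite{D16b}, our mechanism has affinity $1$ and polynomial taxation complexity: a menu is described by a scale and $O(\log\log(m+n))$ bits per item. For submodular bidders it uses only demand and value queries. Thus, for polynomially many bidders none of whom is dominant, Dobzinski's question has a positive answer.

\paragraph{Impossibility results.} Let $n=\poly(m)$. A proof that deterministic mechanisms need exponential communication, or exponential taxation complexity, to reach the ratio $\alpha$ must use the approximation guarantee on instances with a dominant bidder. No such proof can extend to mixtures of two deterministic mechanisms.

\paragraph{What we do not prove.} We do not remove the additive term $\vmax$ deterministically. Our communication bound is polynomial only for $n\le 2^{(\log m)^c}$, where $c>0$ is a constant. The exponent in $\alpha$ is very large, and we have not tried to reduce it. Finally, the mechanism uses fixed tables obtained by the probabilistic method, and we make no claim about its running time.

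\medskip
Throughout, logarithms are binary and $\lambda=\log\log(m+n)$. We assume that $n\ge2$. By adding worthless items, we may also assume that $m$, and hence $\lambda$, exceeds any given constant.

\section{Guessing a Good Seed: $\poly(\log\log N)$ Players Suffice}\label{sec-hats}

A \emph{hat game} consists of a finite set of seeds and a family of possible \emph{bad sets} of seeds. Each of $k$ players is given a bad set. A \emph{strategy} assigns each player a seed as a function of the bad sets of the other players. It \emph{loses} if every player's seed belongs to his own bad set. A distribution over strategies has \emph{error} $\delta$ if, on every profile of bad sets, it loses with probability at most $\delta$.

\begin{theorem}\label{thm-hats}
For all sufficiently large $b$ and $N$:
\begin{enumerate}[noitemsep]
\item There are $U\le 2^{\log^2 b}$ and $k=O(\log\log b)$ such that, if the bad sets are the subsets of $[U]$ of size at most $b$, then $k$ players have a strategy that never loses.
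\item If $1/N\le\rho\le1$ and the bad sets are the subsets of $[N]$ of size at most $(1-\rho)N$, then $O((\log\log N)^4/\rho)$ players have a strategy that never loses.
\end{enumerate}
\end{theorem}

\subsection{A Warm-up}

The following two-player strategy is similar to the strategies for bipartite graphs in \cite{BHKL08}. Each player has at most $b$ bad seeds. Alice's seeds are the numbers in $[b^2+1]$, and Bob's seeds are sets of at most $b$ such numbers. Bob picks Alice's bad set. Alice picks a number that appears in none of Bob's bad seeds. If Bob's choice is bad, then Alice has avoided her own bad set.

Unfortunately, Bob needs exponentially many seeds. To avoid this we will play many games at once, and only reduce the number of lost games to about its square root.

\subsection{The Full Result}

\begin{lemma}[amplification]\label{lem-amp}
Let $\ell$ be a sufficiently large integer and let $D=\lceil\log\log\ell\rceil+1$. If $k$ players can achieve error $\ell^{-3(D+2)}$, then $(D+1)k$ players can achieve error $2^{-\ell}$.
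\end{lemma}

\begin{proof}
Divide the players into teams $0,\dots,D$ of size $k$. Let $r_D=1$ and $r_{s-1}=r_s(r_s+1)$. By induction, $2^{2^{j-1}}\le r_{D-j}<2^{2^j}$ for $j\geq1$. Hence $r_0\ge\ell$, and $r_s\le\ell^2$ for $s\ge1$. Let $\Omega$ be an alphabet of size $\ell^3$.

Draw the following $k$-player strategies independently from the given distribution. Team $0$ gets a strategy $\sigma_0(y)$ for every $y\in\Omega^D$. Team $s\ge1$ gets a strategy $\sigma_s(y,L)$ for every $y\in\Omega^{D-s}$ and every $L\subseteq\Omega$ with $|L|\le r_s$.

Fix a profile of bad sets. Let $Y_0$ be the set of strings $y$ for which $\sigma_0(y)$ loses. Call $L$ \emph{dangerous} for team $s$ if $\sigma_s(y,L)$ loses for at least $r_s$ strings $y$. The expected size of $Y_0$ is at most $1$. The expected number of dangerous sets of team $s$ is at most
\[
(|\Omega|+1)^{r_s}\left(|\Omega|^D\ell^{-3(D+2)}\right)^{r_s}\le1 .
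\]
Each of these $D+1$ counts is a sum of independent indicators, so it reaches $\ell$ with probability at most $1/\ell!$. Thus all the counts are below $\ell$, except with probability $(D+1)/\ell!\le2^{-\ell}$. We describe a strategy that does not lose in this event. Choices that are undefined outside this event are made by a fixed default.

For $s\ge1$, let $x_s$ be the first letter that belongs to no dangerous set of team $s$. It exists since $(\ell-1)r_s<|\Omega|$. Define
\begin{align*}
L_s&=\{x\in\Omega:\ yx\in Y_{s-1}\text{ for at least $r_s$ strings } y\in\Omega^{D-s}\},\\
Y_s&=\{y\in\Omega^{D-s}:\ yx_s\in Y_{s-1}\text{ and $\sigma_s(y,L_s)$ loses}\}.
\end{align*}
We claim that $|Y_s|<r_s$ for all $s$. This holds for $s=0$. If it holds for $s-1$, then $|L_s|\le r_s$, so $Y_s$ is well defined. If we had $|Y_s|\ge r_s$, then $L_s$ would be dangerous and would contain $x_s$, a contradiction. In particular, $Y_D$ is empty.

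Team $0$ plays $\sigma_0(x_D\cdots x_1)$, and team $s\geq1$ plays $\sigma_s(x_D\cdots x_{s+1},L_s)$. This is a legal strategy, because the letters depend only on later teams and $L_s$ depends only on earlier teams. If all teams lose, then by induction $x_D\cdots x_{s+1}\in Y_s$ for every $s$. For $s=D$ this places the empty string in $Y_D$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-hats}]
If the error is less than the reciprocal of the number of profiles, then some fixed strategy never loses.

For the first part, let $\ell=b^2$ and $U=b\ell^{3(D+2)}$. A single player who picks a uniform seed has error $b/U$. By the lemma, $k=D+1$ players achieve error $2^{-b^2}$. There are at most $(U+1)^{bk}<2^{b^2}$ profiles.

For the second part, let $\ell_2=N^3$ and $\ell_1=\lceil\log^2\ell_2\rceil$. For large $\ell$, error $2^{-\log^2\ell}$ meets the hypothesis of the lemma. Start with $\lceil\rho^{-1}\log^2\ell_1\rceil$ players who pick independent uniform seeds. Apply the lemma with $\ell_1$, and then with $\ell_2$. We obtain $k=O((\log\log N)^4/\rho)$ players with error $2^{-N^3}$. There are at most $2^{Nk}<2^{N^3}$ profiles.
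\end{proof}

\section{Learning Prices with a Short Seed}\label{sec-seed}

\begin{theorem}\label{thm-seed}
There are $N=2^{\poly(\lambda,\log n)}$ and $\beta=O(\lambda^3)$ with the following property. For every $\tau>0$ there are $N$ deterministic item-pricing mechanisms whose average welfare is at least $\OPT/\beta$ on every XOS profile with $\vmax\le\tau\le\OPT$. All of them can be run with a total of $nN$ demand queries.
\end{theorem}

The theorem also applies, with the same $N$ and $\beta$, to any subset of the bidders and items. Absent bidders are skipped and absent items are never offered.

\subsection{The Sample Space}

Let $T=\lceil\log\log4m\rceil$, $H=T+2$ and $\epsilon=\frac1{16T}$. The next lemma is proved in Appendix~\ref{app-max}.

\begin{lemma}\label{lem-max}
There are an integer $20\le d\le\poly(T,\log n)$, vectors $a_1,\dots,a_n\in\{\pm1\}^d$, and a random vector $y\in\mathbb Z^d$ with the following properties. Let $\mu$ be the uniform measure on $G=\mathbb Z_{Hd}^d$, and let $\Gamma=84d/\epsilon^2$.
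\begin{enumerate}[noitemsep]
\item $|\langle a_i,a_j\rangle|\le\epsilon d$ for all $i\ne j$.
\item With probability at least $1-\epsilon$, $y$ is \emph{tame}, that is, $|\langle a_j,y\rangle|\le\epsilon d$ for all $j$.
\item For every $F\subseteq G$,
\[
\mu\left\{z:\ \Pr\nolimits_y[z-a_j+y\in F]\ge\epsilon\text{ for some }j\right\}\le\Gamma\cdot\mu(F).
\]
\end{enumerate}
\end{lemma}

A union bound would give the third property with $n/\epsilon$ in place of $\Gamma$. We will lose a factor of $\log\Gamma$ in the welfare, so it is essential that $\Gamma$ is only polylogarithmic.

The \emph{position} of bidder $j$ at $z\in G$ is $\pos_j(z)=\langle a_j,z\rangle/d \bmod H$. For uniform $z$, it is uniform over the multiples of $1/d$ in $[0,H)$. For $1\le t\le T+1$ define the \emph{zone}
\[
Z_t=[t-w_t,\ t+w_t],\qquad w_t=\tfrac18+(T+1-t)\epsilon<\tfrac14 .
\]
Suppose that $\pos_j(z)\in Z_{t+1}$ and that $y$ is tame. Passing from $z$ to $z-a_j+y$ moves bidder $j$ into $Z_t$, and moves every other bidder by at most $2\epsilon$.

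\subsection{The Auctions}

An integer \emph{level} $c$ stands for $\pr(c)=2^c\tau/(4m)$. In an \emph{auction}, the participants arrive in order of their indices, and each buys his demand among the unsold items at fixed prices. We maintain an estimate $L_t(z,e)$ of the right level for each item $e$, starting from $L_0=0$. For $t=1,\dots,T$ and all $z\in G$:

\begin{enumerate}
\item In auction $(t,z)$ the participants are the bidders with $\pos_j(z)\in Z_t$. The level of item $e$ is $p_t(z,e)$, the least multiple of $2^{T-t}$ that is strictly greater than $L_{t-1}(z,e)$.
\item For each participant $j$, let $o_t(z,j,e)=p_t(z,e)$ if $e$ is sold before $j$ arrives. Otherwise, let $o_t(z,j,e)=L_{t-1}(z,e)$.
\item Let $L_t(z,e)$ be the largest $c\ge1$ such that some $j$ with $\pos_j(z)\in Z_{t+1}$ satisfies
\[
\Pr\nolimits_y\left[\text{$y$ is tame and } o_t(z-a_j+y,j,e)\ge c\right]\ge\epsilon .
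\]
If there is no such $c$, let $L_t(z,e)=0$.
\end{enumerate}

In words, for each bidder of the next round we examine what he would have found had he been moved to the current round. This does not require his valuation.

Finally, let $\Delta=\lceil T\log\Gamma\rceil=O(\lambda^2)$. For $0\le u<\Delta$, auction $(T+1+u,z)$ is held among the bidders in $Z_{T+1}$, with levels $L_T(z,e)-u$. A \emph{seed} is a pair $(t,z)\in[T+\Delta]\times G$. Its mechanism outputs the allocation and payments of auction $(t,z)$; all other auctions are only simulated. There are $N=(T+\Delta)(Hd)^d$ seeds, and each auction makes at most $n$ demand queries.

\begin{claim}
Every seed defines an item-pricing mechanism.
\end{claim}

\begin{proof}
Let $I_t=[\frac34-2t\epsilon,\ t+\frac14+2t\epsilon]$, which is disjoint from $Z_{t+1}$. It suffices to show that $L_t(z,\cdot)$ depends only on the valuations of bidders whose positions at $z$ lie in $I_t$.

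This is trivial for $t=0$. For $t\geq1$, consider a point $z'=z-a_j+y$ used in Step 3. By induction, $o_t(z',j,\cdot)$ depends only on bidders with positions at $z'$ in $I_{t-1}$, and on predecessors of $j$ with positions at $z'$ in $Z_t$. Bidder $j$ is not among them, since $\pos_j(z')\in Z_t$. Hence their positions at $z$ are within $2\epsilon$ of $I_{t-1}\cup Z_t$, and so lie in $I_t$.
\end{proof}

\subsection{The Welfare}

Fix an optimal allocation $(O_1,\dots,O_n)$. Let $q_e$ be the supporting price of $e\in O_i$, so that $\sum_eq_e=\OPT$. Items with $q_e<\tau/(2m)$ contribute at most $\OPT/2$, and we ignore them.

Fix any other item $e\in O_i$. Let $c_e$ be the level with $q_e/4<\pr(c_e)\le q_e/2$. Since $q_e\le\tau$, we have $0\le c_e<2^T$. For uniform $z$, let $R_t(e)$ be the expected revenue from $e$ in auction $(t,z)$. Let $A_t(e)$ be the probability that $i$ participates in this auction and finds $e$ unsold at a price of at most $q_e/2$.

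The first claim says that underestimates are rare unless $i$ often finds $e$ available and cheap.

\begin{claim}\label{cl-low}
$\mu\{z:\pos_i(z)\in Z_{T+1},\ L_T(z,e)<c_e\}\le2\sum_{t\le T}A_t(e)$.
\end{claim}

\begin{proof}
Let $c^t$ be $c_e$ rounded down to a multiple of $2^{T-t}$, and let
\[
\delta_t=\mu\{z:\pos_i(z)\in Z_{t+1},\ L_t(z,e)<c^t\}.
\]
Since $c^0=0$, we have $\delta_0=0$. Suppose that $z$ is counted in $\delta_t$. By Step 3, with probability at least $1-2\epsilon$ the point $z'=z-a_i+y$ satisfies $\pos_i(z')\in Z_t$ and $o_t(z',i,e)<c^t$.

If such a point $z'$ is not counted in $\delta_{t-1}$, then $c^{t-1}\le L_{t-1}(z',e)<c^t$. It follows that $p_t(z',e)=c^t\le c_e$, and that $e$ is unsold when $i$ arrives. Translations preserve $\mu$, and therefore
\[
(1-2\epsilon)\delta_t\le\delta_{t-1}+A_t(e).
\]
The claim follows since $(1-2\epsilon)^{-T}\le2$.
\end{proof}

The second claim says that large overestimates are paid for by revenue.

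\begin{claim}\label{cl-high}
$\mu\{z:L_T(z,e)\ge c_e+\Delta\}\le\frac4{q_e}\sum_{t\le T}R_t(e)$.
\end{claim}

\begin{proof}
Let $c=c_e+\Delta$ and $\eta_t=\mu\{z:L_t(z,e)\ge c\}$. Let $F$ be the set of points $z'$ such that $L_{t-1}(z',e)\ge c$, or $e$ is sold at level at least $c$ in auction $(t,z')$. If $L_t(z,e)\ge c$, then $\Pr_y[z-a_j+y\in F]\ge\epsilon$ for some $j$. By Lemma~\ref{lem-max},
\[
\eta_t\le\Gamma\left(\eta_{t-1}+R_t(e)/\pr(c)\right).
\]
Now use $\eta_0=0$ and $\pr(c)\ge\Gamma^Tq_e/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-seed}]
Bidder $i$ lies in $Z_{T+1}$ with probability at least $\frac1{5H}$. If in addition $c_e\le L_T(z,e)<c_e+\Delta$, then one of the last $\Delta$ auctions offers $e$ at level exactly $c_e$. In that auction $e$ is either sold for more than $q_e/4$ or available to $i$. Combining this with Claims \ref{cl-low} and \ref{cl-high},
\[
\frac{q_e}{5H}\le4\sum_{t=1}^{T+\Delta}\left(\frac{q_e}2A_t(e)+R_t(e)\right).
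\]
A participant $i$ could buy all available items $e\in O_i$ that cost at most $q_e/2$. By the XOS property, his profit is at least the sum of $q_e/2$ over these items. Hence $\sum_e(\frac{q_e}2A_t(e)+R_t(e))$ is at most the expected welfare of auction $(t,z)$. Summing over the items proves the theorem with $\beta=40H(T+\Delta)$.
\end{proof}

\section{Splitting the Market: Welfare $\OPT/\poly(\lambda)-\vmax$}\label{sec-main}

\begin{theorem}\label{thm-main}
There are $\alpha=\poly(\lambda)$ and a deterministic item-pricing mechanism for XOS bidders, with communication complexity $\poly(m)\cdot2^{\poly(\log n)}$, whose welfare is at least $\OPT/\alpha$ whenever $\vmax\le\OPT/\alpha$.
\end{theorem}

We use both parts of Theorem~\ref{thm-hats}. The \emph{inner strategy} is given by the second part, for the $N$ seeds of Theorem~\ref{thm-seed} and $\rho=\frac1{2\beta}$. It has $g=\poly(\lambda)$ players. The \emph{outer strategy} is given by the first part, for $b=2^{\lceil\lambda^2\rceil}$. It has $k=O(\log\lambda)$ players and seed set $[U]$, where $\log U=\poly(\lambda)$. Let
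\[
K=3k,\qquad S=2k\cdot2^K\cdot100^k=\poly(\lambda),\qquad r=1600\,(3K+\lceil\log3g\rceil)=O(\log\lambda).
\]
For a set $X$ of bidders, $W(X)$ is the optimum of the configuration LP with these bidders and all items (see Appendix~\ref{app-formal}). We write $v^X$ for the profile $v$ with the valuations in $X$ replaced by zero, and $v^i$ for $v^{\{i\}}$.

\subsection{Part 1: Tests, Cells and Lists}

A \emph{tag} is either an unordered pair of elements of $\mathbb Z_3\times[K]$, or an integer between $1$ and $\lceil\log3g\rceil$. A \emph{test} is a tag together with a set $E\subseteq[U]$ of size at most $S$. Each test assigns a fixed bit to every bidder and every item. A \emph{cell} is specified by at most $r$ tests and a required bit for each. It consists of the bidders and items that meet all the requirements. A cell is \emph{fresh} for $B\subseteq[U]$ if each of its tests has $E\not\subseteq B$.

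\begin{lemma}\label{lem-list}
There are $\Lambda=\poly(\lambda)$ and a choice of the bits with the following property. Let $\omega$ be a nonnegative matrix on $[n]\times M$, with total weight at least $\Lambda$ and all row and column sums at most $1$. Then there is $B\subseteq[U]$ with $|B|\le b$ such that, in every cell that is fresh for $B$, the bidder--item pairs have total weight at least $2$.
\end{lemma}

\begin{proof}
The number $V$ of cell specifications satisfies $\ln V=\poly(\lambda)$. Let
\[
\xi=4^{-r},\qquad \nu=\lceil32\ln V/\xi\rceil,\qquad \ell=\lceil32\ln(mn)/\xi\rceil,\qquad \Lambda=4\nu .
\]
Choose all bits independently and uniformly. Consider $\ell$ cells, no two of which share a test. Call a bidder--item pair \emph{neglected} if it lies in fewer than $\xi\ell/2$ of them. By the Chernoff bound, this has probability at most $e^{-\xi\ell/8}$. These events are independent for the pairs of a matching. Since $V^\ell(mn)^\nu e^{-\xi\ell\nu/8}<1$, we can fix the bits so that no such family of cells neglects a matching of size $\nu$.

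The pairs neglected by any such family are then covered by $2\nu$ rows and columns, so they carry at most half of the weight of $\omega$. Hence one of the $\ell$ cells contains weight at least $\xi\Lambda/4\ge2$.

Call a cell \emph{poor} if it contains weight less than $2$. Take a maximal family of poor cells, no two of which share a test. It has fewer than $\ell$ members. Let $B$ be the union of the sets $E$ in its tests. Then $|B|\le\ell rS\le\poly(\lambda)\cdot2^\lambda\le b$. A fresh cell shares no test with the family, so by maximality it is not poor.
\end{proof}

Fix $\tau>0$. We associate a \emph{list} $B(X)$ with every set $X$ of bidders. Suppose that $W(X)\ge\Lambda\tau$ and that $v_i(M)\le\tau$ for all $i\in X$. The bidders of $X$ compute an optimal LP solution $(\phi_{i,O})$, and report supporting prices $q_{i,O}$ for the bundles $O$ in its support. The matrix
\[
\omega(i,e)=\frac1\tau\sum_{O\ni e}\phi_{i,O}\,q_{i,O}(e)
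\]
satisfies the hypotheses of Lemma~\ref{lem-list}. Let $B(X)$ be the first set that satisfies its conclusion. For all other sets $X$, let $B(X)=\emptyset$. In either case the list depends only on the valuations in $X$.

Restricting the LP solution to a fresh cell leaves value at least $2\tau$. Since the integrality gap is at most $2$, we get:

\begin{claim}\label{cl-fresh}
Suppose that $W(X)\ge\Lambda\tau$ and $\vmax\le\tau$. If a cell is fresh for $B(X)$, then the bidders of $X$ in the cell can obtain welfare at least $\tau$ from the items in the cell.
\end{claim}

\subsection{Part 2: Slots and Blocks}

A \emph{scale} is an integer $h$, and $\tau_h=2^h$. The following definitions are made separately at every scale, with $\tau=\tau_h$. We state them for even $h$. For odd $h$, the order of the bidders is reversed.

For integers $0\le x\le x'\le n$, call the interval of bidders $(x,x']$ \emph{heavy} if $W((x,x'])\ge\Lambda\tau_h$. Let $\nx(x)$ be the least $x'$ for which $(x,x']$ is heavy, or $\infty$ if there is none. This function is nondecreasing. Let $x_0=0$ and $x_{t+1}=\nx(x_t)$, and let $P=P_h(v)$ be the last index with $x_P<\infty$. Equivalently, $P$ is the maximum number of disjoint heavy intervals. Consequently,
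\begin{equation}\label{eq-count}
P_h(v^i)\in\{P_h(v)-1,\ P_h(v)\}.
\end{equation}
We also cut from the other end. Let $\bar x_0=n$, and let $\bar x_{u+1}$ be the greatest $x$ for which $(x,\bar x_u]$ is heavy. By induction on $u$,
\begin{equation}\label{eq-back}
x_{P-u}\le\bar x_u<x_{P-u+1}\qquad(0\le u\le P).
\end{equation}

\paragraph{Markers.} A change in one valuation may move all later points $x_t$. We therefore need reference points that are determined locally. Consider the graph on $\{0,\dots,n\}$ in which $x<x'$ are adjacent if $(x,x']$ is not heavy. Every set $[x,\nx(x))$ is a clique. Call $[x_t,x_{t+1})$ \emph{segment $t$}. Edges join only equal or consecutive segments, so an independent set in a ball of radius $j$ has at most $2j+1$ vertices.

The \emph{markers} are the maximal independent set given by Theorem~\ref{thm-mis}. Whether a vertex is a marker is determined by the adjacency lists within distance $R=O(\log^*n)$ of it. Each segment contains at most one marker, and any three consecutive nonempty segments contain at least one. The list of a marker $x$ is $B((x,\nx(x)])$.

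\paragraph{Regular profiles.} Let $w=2(R+100)$ and $Q=10(K+2)w(\Lambda+1)=\poly(\lambda)$. The \emph{territory} of a scale is the interval $(0,x_{(K+2)w}]$. A profile is \emph{regular at $h$} if $\vmax\le2\tau_h$ and $W([n])\ge Q\tau_h$.

In such a profile, at each of the scales $h-1,h,h+1$, every interval $(x_t,x_{t+1}]$ has $W\le2(\Lambda+1)\tau_h$, and so does the final remainder. By subadditivity, the three territories exist and each has $W\le Q\tau_h/5$. In particular, two of them cannot cover all bidders. Consecutive scales start from opposite ends, so the territory of $h$ is disjoint from those of $h-1$ and $h+1$.

\paragraph{Blocks.} A \emph{slot} is a pair $(h,a)$ with $a\in[K]$. Let $\kappa_a$ be the first marker at or after $x_{aw}$. The \emph{core} of the slot is $(\kappa_a,\nx(\kappa_a)]$. For an integer $p$, which should be thought of as a guess of $P$, the \emph{block} $(h,a,p)$ is
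\[
X=(x_{aw},\ \bar x_{p-aw-6}].
\]
The left endpoint is determined by the bidders to its left, and the right endpoint by the bidders to its right. Thus \emph{changing valuations inside $X$ does not change $X$.} If $v$ is regular at $h$ and $|p-P|\le1$, we call the block \emph{valid} in $v$. In that case \eqref{eq-back} gives
\begin{equation}\label{eq-block}
(x_{aw},x_{aw+5}]\subseteq X\subseteq(x_{aw},x_{aw+8}].
\end{equation}
Since $\kappa_a<x_{aw+3}$, a valid block contains the core of its slot.

\subsection{Part 3: The Cells of a Block}

A \emph{team} is a set of $k$ slots of one scale. Its members, seated in increasing order, play the outer strategy with the lists of their cores as bad sets.

We want two slots to divide the bidders and items by a test that includes the seeds that they receive in their teams, but depends on neither of them. This cannot be done exactly, because a block influences where the later slots are. We will reduce that influence to a constant number of possibilities, and require the block to pass the tests for all of them.

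\paragraph{Summaries.} Fix a scale, one or two \emph{hidden} slots, and an \emph{anchor} $z_a\in\{0,\dots,n\}$ for every hidden slot $a$. For a slot $c$ that is not hidden, let $a$ be the largest hidden slot below $c$. If there is none, let $a=0$ and $z_0=x_{w/2}$. The \emph{window} of $c$ is the set of markers in
\[
\left[\nx^{s-50}(z_a),\ \nx^{s+50}(z_a)\right),\qquad s=(c-a)w-w/2,
\]
where superscripts denote iteration. A window has at most $100$ markers.

Choose $k-1$ slots that are not hidden, one marker from each of their windows, and a seat for one additional player. Seat the chosen slots in increasing order in the other seats, and give them the lists of the chosen markers. The outer strategy then assigns a seed to the additional player. The \emph{summary} is the set of all seeds obtained in this way. Its size is at most $S/2$.

Call two slots $A=(h,a)$ and $C=(h',c)$ \emph{neighbors} if $|h-h'|\le1$; we allow $A=C$. If $h=h'$, a \emph{summary for $\{A,C\}$} is a summary at scale $h$ in which $a$ and $c$ are hidden. Otherwise, it is the union of a summary at scale $h$ that hides $a$ and a summary at scale $h'$ that hides $c$. The summary is
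\begin{itemize}[noitemsep]
\item \emph{exact} if each anchor $z_{a'}$ is the first marker at or after $x_{a'w+w/2}$;
\item \emph{approximate} if each anchor $z_{a'}$ is a marker in $[x_{a'w+w/2-20},\ x_{a'w+w/2+20})$.
\end{itemize}
A profile has at most $40^2=1600$ approximate summaries for $\{A,C\}$.

\begin{lemma}\label{lem-summary}
Let $X$ be a block of slot $A=(h,a)$ that is valid in $v$, and let $C$ be a neighbor of $A$.
\begin{enumerate}[noitemsep]
\item The exact summary for $\{A,C\}$ in $v$ is an approximate summary for $\{A,C\}$ in $v^X$.
\item Consider a team that contains $A$ and whose other members differ from $C$. The seed that $A$ receives in this team in $v$ belongs to every approximate summary for $\{A,C\}$ in $v^X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The territories of scales $h\pm1$ are disjoint from $X$, so the anchors and summaries at these scales are the same in $v$ and $v^X$. Consider scale $h$. Let $x_t$ refer to $v$ and $x'_t$ to $v^X$. Segments are numbered as in $v$.

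We have $x'_t=x_t$ for $t\le aw$. By \eqref{eq-block}, $x'_{aw+1}\le x_{aw+9}$, and the function $\nx$ is unchanged from $x_{aw+8}$ on. Zeroing valuations can only increase $\nx$. Hence
\begin{equation}\label{eq-shift}
x_t\le x'_t\le x_{t+8}\qquad\text{for all }t.
\end{equation}
Vertices outside segments $aw-1,\dots,aw+8$ have the same adjacency lists in the two profiles. Therefore the markers agree outside segments $aw-R-2,\dots,aw+R+9$. Call these segments \emph{affected}.

Let $a'$ be a hidden slot and $t=a'w+w/2$. Its exact anchor in $v$ lies in $[x_t,x_{t+3})$, which is unaffected. By \eqref{eq-shift}, this anchor is allowed in an approximate summary in $v^X$. Again by \eqref{eq-shift}, every anchor allowed there lies in $[x_{t-20},x_{t+28}]$. The default anchor $z_0$ is the same in both profiles, and lies in this range for $a'=0$.

Use any such anchor to compute the window of a slot $c$ in $v$. By monotonicity of $\nx$, the defining interval contains $[x_{cw-22},x_{cw+30})$ and is contained in $[x_{cw-70},x_{cw+78})$. Thus the window contains $\kappa_c$ and lies in unaffected segments. Since $a$ is hidden, either $a\le a'$ or $a>c$. So the iterations of $\nx$ from the anchor, and the intervals that define the lists in the window, all lie on one side of $X$.

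It follows that these anchors give the same windows and the same lists in $v$ and in $v^X$. This proves the first part. The second part holds because the window of each other team member $c$ contains $\kappa_c$.
\end{proof}

\paragraph{Cells and submarkets.} Let $X$ be the block $(h,a,p)$ of slot $A$. For $j\in[g]$, \emph{cell $j$} of the block has the following requirements.
\begin{enumerate}
\item For every neighbor $C=(h',c)\ne A$ and every approximate summary $E$ for $\{A,C\}$ in $v^X$, take the test with tag $\{(h\bmod3,a),(h'\bmod3,c)\}$ and set $E$. Its bit must be $0$ if $A$ precedes $C$ lexicographically, and $1$ otherwise.
\item For every approximate summary $E$ for $\{A,A\}$ in $v^X$, the tests with set $E$ and tags $1,\dots,\lceil\log3g\rceil$ must spell a fixed binary encoding of $(p\bmod3,\ j)$.
\end{enumerate}
Distinct neighbors of $A$ have distinct tags, and at most $r$ tests are used. \emph{Submarket $(h,a,p,j)$} consists of the bidders of $X$ in cell $j$ and the items in cell $j$. Neither set changes when the valuations in $X$ change.

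\begin{claim}\label{cl-disjoint}
Consider two distinct submarkets whose blocks are valid in $v$ and whose scales differ by at most $1$. They share no bidder and no item.
\end{claim}

\begin{proof}
Let $A$ and $C$ be their slots. By Lemma~\ref{lem-summary}, both cells use the exact summary for $\{A,C\}$ in $v$. If $A\ne C$, they require opposite bits of the same test. If $A=C$, they require different encodings, since the three valid values of $p$ are distinct modulo $3$.
\end{proof}

\begin{claim}\label{cl-lucky}
Suppose that $v$ is regular at $h$ and $\vmax\le\tau_h$. There is $a\in[K]$ such that each of the $g$ submarkets of block $(h,a,P_h(v))$ has optimal welfare at least $\tau_h$.
\end{claim}

\begin{proof}
Say that a slot \emph{wins} in a team if its seed is outside its list. Call slot $a$ of scale $h$ \emph{lucky} if, for every $c\ne a$, it wins in some team that does not contain $c$.

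Suppose that no slot is lucky, and for each $a$ choose a witness $c(a)\neq a$. The graph on $[K]$ with edges $\{a,c(a)\}$ has average degree at most $2$. By Tur\'an's theorem it has an independent set of size $K/3=k$. This set is a team, so one of its members $a$ wins in it. The team does not contain $c(a)$, a contradiction.

Let $a$ be lucky. By the second part of Lemma~\ref{lem-summary}, every summary used by its block contains a seed outside the list of its core. So all $g$ cells are fresh for that list. The core is heavy and is contained in the block, so Claim~\ref{cl-fresh} applies.
\end{proof}

\subsection{Part 4: The Mechanism}

The prices of bidder $i$ are computed from $v^i$ as follows.
\begin{enumerate}
\item Scale $h$ is \emph{open} for $i$ if $\max_{j\ne i}v_j(M)\le\tau_h$ and $Q\tau_h\le W([n]\setminus\{i\})\le3Q\tau_h$.
\item A block $(h,a,p)$ of $v^i$ is \emph{offered} to $i$ if it contains $i$, scale $h$ is open for $i$, and $p\in\{P_h(v^i),P_h(v^i)+1\}$.
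\item If $i$ belongs to no submarket of an offered block, all his prices are $\infty$. Otherwise, let $(h,a,p,j)$ be his submarket.
\item Each of the other $g-1$ submarkets of this block simulates all $N$ mechanisms of Theorem~\ref{thm-seed} with $\tau=\tau_h$. Its bad set consists of all seeds except the $\lceil N/(2\beta)\rceil$ of highest welfare, with ties broken by a fixed order.
\item The inner strategy assigns a seed to submarket $j$. Bidder $i$ faces the prices that the mechanism of this seed presents to him in submarket $j$. All other items have price $\infty$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
\emph{The prices are well defined.} The scales open for $i$ differ by at most $1$, and the blocks offered to him are valid in $v^i$. By Claim~\ref{cl-disjoint}, the submarket in Step 3 is unique, and $i$ takes no part in Step 4. In Step 5 the seed defines an item-pricing mechanism, so his prices do not depend on $v_i$.

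\smallskip
\emph{Feasibility.} Suppose that bidders $i\ne i'$ are offered blocks at scales $h\le h'$, respectively. Then $\vmax\le\tau_{h'}$, and
\[
Q\tau_{h'}\le W([n])\le W([n]\setminus\{i\})+v_i(M)\le3Q\tau_h+\tau_{h'} .
\]
Hence $h'\le h+1$, and the true profile $v$ is regular at both scales. A block of $v^i$ that contains $i$ is also a block of $v$, with the same submarkets. The same holds for $i'$. By \eqref{eq-count}, both blocks are valid in $v$.

If the two bidders are in different submarkets, Claim~\ref{cl-disjoint} shows that they are offered disjoint sets of items. If they are in the same submarket, they are assigned the same seed, and their bundles belong to the same feasible allocation.

\smallskip
\emph{Welfare.} Let $\alpha=6Q\beta=\poly(\lambda)$, and suppose that $0<\vmax\le\OPT/\alpha$. Choose $h$ with
\[
(Q+1)\tau_h\le W([n])<2(Q+1)\tau_h .
\]
Then $\OPT\le W([n])\le3Q\tau_h$, and so $\vmax\le\tau_h$. It follows that $h$ is open for every bidder. By \eqref{eq-count}, the block given by Claim~\ref{cl-lucky} is offered to all its members.

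Theorem~\ref{thm-seed} applies to each submarket of this block. The welfare of a submarket never exceeds its optimum, so at least a $\frac1{2\beta}$ fraction of the seeds yield at least a $\frac1{2\beta}$ fraction of that optimum. Thus every seed outside the submarket's bad set yields welfare at least $\tau_h/(2\beta)\ge\OPT/\alpha$. The inner strategy gives such a seed to at least one submarket.

\smallskip
\emph{Communication.} At most four blocks $X$ are offered to bidder $i$. To compute his prices, the other bidders solve the LP for every interval in $v^i$ and in each $v^X$, and report supporting prices. This determines the open scales, markers, lists and cells. They then answer $O(gnN)$ demand and value queries. Since $\log N=\poly(\lambda,\log n)\le\poly(\log n)+O(\log m)$, the total over all bidders is $\poly(m)\cdot2^{\poly(\log n)}$.
\end{proof}

The only super-polynomial cost is the enumeration of the seeds of Theorem~\ref{thm-seed}. A version of that theorem with polynomially many seeds would therefore answer the first question below.

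\begin{open}
Can the guarantee of Theorem~\ref{thm-main} be obtained with $\poly(m,n)$ communication?
\end{open}

\begin{open}
Is the last coin necessary? That is, can a deterministic truthful mechanism with quasi-polynomial communication obtain a $\poly(\lambda)$-approximation on all XOS instances?
\end{open}

\appendix

\section{Formalities}\label{app-formal}

\subsection{Valuations and the Configuration LP}

A valuation is \emph{XOS} if it is a maximum of nonnegative additive functions. Every bundle $O$ then has \emph{supporting prices} $q_e\ge0$, with $\sum_{e\in O}q_e=v(O)$ and $\sum_{e\in O'}q_e\le v(O')$ for all $O'\subseteq O$. Monotone normalized submodular valuations are XOS, and their supporting prices can be found with value queries. We assume that values are represented by $\poly(m)$ bits. A \emph{demand query} returns a profit-maximizing bundle at given item prices, with ties broken by a fixed rule.

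The \emph{configuration LP} for a set $X$ of bidders maximizes $\sum_{i\in X,O}\phi_{i,O}v_i(O)$ over $\phi\ge0$. Its constraints are $\sum_O\phi_{i,O}\le1$ for each bidder $i$, and $\sum_{i,O\ni e}\phi_{i,O}\le1$ for each item $e$. Its optimum $W(X)$ is monotone and subadditive in $X$, and $W(\{i\})=v_i(M)$. We use two known facts.
\begin{enumerate}[noitemsep]
\item An optimal solution of polynomial support can be found deterministically with polynomially many demand and value queries to the bidders of $X$ \cite{NS06,BN05}. We fix one such protocol.
\item For XOS valuations, some integral allocation has at least a $1-1/e$ fraction of the LP value \cite{DS06}.
\end{enumerate}

\subsection{Item-Pricing Mechanisms Are Truthful}

An item-pricing mechanism is implemented as follows. For each $i$, the other bidders run a separate protocol that computes the prices of $i$. Each bidder then names a bundle, receives it, and pays its price. If the named bundles overlap, which cannot happen under truthful play, nothing is allocated or paid.

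If the others follow the protocol, bidder $i$ cannot change his prices. Truthful play gives him the maximum profit at these prices, which is nonnegative. Hence truthful play is an ex-post Nash equilibrium.

\subsection{Local Maximal Independent Sets}

\begin{theorem}[Schneider and Wattenhofer \cite{SW10}]\label{thm-mis}
Fix a polynomial $f$. Consider graphs on $\{0,\dots,n\}$ in which every independent set in a ball of radius $j$ has size at most $f(j)$. A deterministic distributed algorithm finds a maximal independent set of such a graph in $O(\log^*n)$ rounds. In particular, whether a vertex is selected is determined by the names and adjacency lists of the vertices within distance $O(\log^*n)$ of it.
\end{theorem}

\section{Proof of Lemma~\ref{lem-max} -- The Maximal Inequality}\label{app-max}

\paragraph{Parameters.} Let
\[
\theta=(\epsilon/30)^2,\qquad \kappa=3\sqrt{d\ln n},\qquad s=\lceil2\kappa\ln n/\theta^2\rceil .
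\]
Since $s$ grows only as $\sqrt d$, we can choose $20\le d\le\poly(T,\log n)$ with $\kappa\le\epsilon d$ and $2ne^{-\epsilon^2d/s}\le\epsilon$.

By Hoeffding's inequality, two random sign vectors have inner product exceeding $\kappa$ in absolute value with probability at most $2n^{-9/2}$. So there are $a_1,\dots,a_n$ with $|\langle a_i,a_j\rangle|\le\kappa$ for all $i\ne j$. This is the first property.

Let the coordinates of $y$ be independent copies of $\mathrm{Bin}(2s,\frac12)-s$. Then $\langle a_j,y\rangle$ is a sum of $2sd$ independent uniform values $\pm\frac12$. It exceeds $\epsilon d$ in absolute value with probability at most $2e^{-\epsilon^2d/s}$. This gives the second property.

\paragraph{A decomposition.} Fix $F\subseteq G$ and let $f(z)=\Pr_y[z+y\in F]$. The characters of $G$ are $z\mapsto e^{2\pi i\langle\omega,z\rangle}$, where $\omega\in[-\frac12,\frac12)^d$ has coordinates that are multiples of $\frac1{Hd}$. With Fourier coefficients taken with respect to $\mu$, and $|\omega|$ denoting the Euclidean norm,
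\[
|\hat f(\omega)|=|\widehat{1_F}(\omega)|\prod_{c=1}^d\cos^{2s}(\pi\omega_c)\le|\widehat{1_F}(\omega)|\,e^{-s|\omega|^2}.
\]
We split $f(z-a_j)-f(z)$ into a part that is small everywhere and a part whose total energy, summed over $j$, is small.

Define a continuous $1$-periodic function $\psi$ as follows. It equals $e^{-2\pi it}-1$ for $|t|\le\theta$, vanishes for $2\theta\le|t|\le\frac12$, and is linear in between. Then $|\psi|\le2\pi\theta$ and $\|\psi'\|_2\le4\pi\sqrt\theta$. Write $\psi(t)=\sum_{u\in\mathbb Z}\psi_ue^{2\pi iut}$. By Cauchy--Schwarz and Parseval,
\[
\sum_u|\psi_u|\le2\pi\theta+\frac{\|\psi'\|_2}{\sqrt{12}}\le10\sqrt\theta=\frac\epsilon3 .
\]
Define
\[
g_j(z)=\sum_u\psi_uf(z+ua_j),\qquad r_j(z)=f(z-a_j)-f(z)-g_j(z).
\]
Since $0\le f\le1$, we have $|g_j|\le\epsilon/3$ everywhere. Moreover, with $t=\langle\omega,a_j\rangle$,
\[
\hat r_j(\omega)=\left(e^{-2\pi it}-1-\psi(t)\right)\hat f(\omega).
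\]
The factor in parentheses has modulus at most $3$, and vanishes when $|t|\le\theta$. Let $J(\omega)$ be the number of indices $j$ with $|\langle\omega,a_j\rangle|>\theta$.

\begin{claim}
$J(\omega)\,e^{-2s|\omega|^2}\le d$ for every $\omega$.
\end{claim}

\begin{proof}
If $|\omega|^2\ge(\ln n)/s$, the claim follows from $J(\omega)\le n$. Otherwise, $\kappa|\omega|^2\le\theta^2/2$. Add the $J=J(\omega)$ vectors in question, with signs that make their inner products with $\omega$ positive. By Cauchy--Schwarz,
\[
J^2\theta^2\le|\omega|^2\,(Jd+J^2\kappa)\le\frac{\theta^2}2\left(\frac{Jd}\kappa+J^2\right).
\]
Hence $J\le d/\kappa\le d$.
\end{proof}

By the claim and Parseval's identity, $\sum_j\|r_j\|_2^2\le9d\,\mu(F)$. If $f(z-a_j)\ge\epsilon$, then either $f(z)\ge\epsilon/3$ or $|r_j(z)|\ge\epsilon/3$. The mean of $f$ is $\mu(F)$, so Markov's inequality gives
\[
\mu\{z:\ f(z-a_j)\ge\epsilon\text{ for some }j\}\le\left(\frac3\epsilon+\frac{81d}{\epsilon^2}\right)\mu(F)\le\Gamma\cdot\mu(F).
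\]
This is the third property. \qed

\end{document}
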